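# Bad is null: the sharp smoothness threshold, and connected fractals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which Hölder classes force weighted badly approximable vectors to have measure zero on a submanifold of $\mathbb R^n$. No condition on curvature or tangent planes is imposed. Below the threshold we construct manifolds on which these vectors have positive measure. The nullity result follows from a structural fact: the badly approximable vectors form a countable union of uniformly disconnected sets. This also shows that, for equal weights, they are null for every non-atomic doubling measure with connected support. Finally, we remove the Diophantine hypothesis from an $S$-arithmetic theorem of Beresnevich, Datta, Ghosh and Ward.

## 1. Introduction

Fix $n\ge2$ and weights $\tau_1\ge\dots\ge\tau_n>0$ with sum $1$. Let
$$\mathbf{Bad}(\tau)=\Big\{x\in\mathbb R^n:\ \inf_{q\in\mathbb N}\max_i\, q^{\tau_i}\operatorname{dist}(qx_i,\mathbb Z)>0\Big\}.$$
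Throughout, $\|\cdot\|$ is the supremum norm, also on exterior powers, and $|E|$ is the Lebesgue measure of $E$.

### Previous results

For equal weights, R. C. Baker [Ba] proved that $\mathbf{Bad}(\tau)$ is null on every $C^1$ submanifold. Koivusalo and Ward [KW] recently showed, for equal weights and $C^2$ manifolds, that the points with a fixed approximation constant have less than full packing dimension, with an explicit bound.

For general weights, Beresnevich, Datta, Ghosh and Ward [BDGW, Theorems 2.1 and 8.1] proved nullity on $d$-dimensional $C^2$ manifolds under a tangent condition: the manifold must locally be a graph over the $d$ coordinates of largest weight. To my knowledge this is the best general result. For nondegenerate manifolds, nullity also follows from the weighted Khintchine theorem of Beresnevich, Datta and Yang [BDY].

On fractals, nullity is known for self-similar measures and several related classes [SW, BHZ, AG, Sh, Z]. The abstract theorem [BDGW, Theorem 4.1(i)] treats products of doubling measures, but requires the approximating points to lie in the support of the measure.

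### New results

For $1\le d<n$ put
$$k=n-d+1,\qquad \beta=\frac{1+\tau_1}{1+\tau_k}\in[1,2).$$
We say that a $C^1$ submanifold is *of class $C^\beta_A$* if it has local parametrisations $F$ satisfying
$$\|DF(s)-DF(s')\|\ll r^{\beta-1}\log^A(1/r)\qquad\text{for small } r=\|s-s'\|.$$
When $\beta=1$ this is no restriction.

**Theorem 1.** *Let $M$ denote a $d$-dimensional $C^1$ submanifold of $\mathbb R^n$.*

*(a) At almost every point of $M\cap\mathbf{Bad}(\tau)$, the tangent space is orthogonal to every coordinate axis of weight $\tau_1$.*

*(b) If $M$ is of class $C^\beta_\beta$, then $M\cap \mathbf{Bad}(\tau)$ is null in $M$.*

*(c) Suppose $\beta>1$, and let $\eta>0$. For some $A$ there is a manifold of class $C^\beta_A$, which is a graph over $(0,1)^d$, whose points lie in $\mathbf{Bad}(\tau)$ for a set of parameters of measure greater than $1-\eta$.*

*Consequently, for $0\le\alpha\le1$, the set $\mathbf{Bad}(\tau)$ is null on every $d$-dimensional $C^{1,\alpha}$ submanifold if and only if*
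$$1+\alpha\ \ge\ \frac{1+\tau_1}{1+\tau_{n-d+1}}.$$

By (a), Theorems 2.1 and 8.1 of [BDGW] hold for $C^1$ manifolds. They then hold for Lipschitz graphs too, since these are covered by countably many $C^1$ manifolds up to a null set. By (b), the tangent condition can be deleted for every $C^{1,1}$ manifold and all weights.

By (c), Baker's theorem fails for curves whenever the weights are unequal. For planar curves and $\tau=(2/3,1/3)$, for example, the threshold is $C^{1,1/4}$. The Hölder exponent in Theorem 1 is exact, but I do not determine the optimal power of the logarithm.

To state the structural result, let $e_0,\dots,e_n$ be the standard basis of $\mathbb R^{n+1}$. Write $\lambda(\Lambda)$ for the least norm of a nonzero vector of a lattice $\Lambda$. Put
$$g_t=\operatorname{diag}(e^t,e^{-\tau_1t},\dots,e^{-\tau_nt}),\qquad u(x)=\begin{pmatrix}1&x\\0&I_n\end{pmatrix},$$
$$B_c=\{x\in\mathbb R^n:\ \lambda(g_tu(x)\mathbb Z^{n+1})\ge c\ \text{ for all }t\ge0\}.$$
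The sets $B_c$ are closed and increase as $c$ decreases. The Dani–Kleinbock correspondence [Kl], in its dual form (see [BNY]), says that
$$\mathbf{Bad}(\tau)=\bigcup_{0<c\le1}B_c.$$
Equip $\mathbb R^n$ with the metric
$$\rho(x,y)=\max_i|x_i-y_i|^{1/(1+\tau_i)}.$$
An *$r$-chain* is a finite sequence whose consecutive points are at $\rho$-distance at most $r$.

**Theorem 2.** *For each $c\in(0,1]$ there are $C,r_0>0$ such that, for $0<r\le r_0$, every $r$-chain in $B_c$ has $\rho$-diameter at most $Cr$.*

Thus $B_c$ is uniformly disconnected at small scales, in the sense of David and Semmes [DaSe].

**Corollary 3.** *Let $\mu$ be a Radon measure on $\mathbb R^n$ that is doubling for $\rho$-balls centred in its support $X$. Suppose $X$ is connected and is not a point. Then $\mu(\mathbf{Bad}(\tau))=0$.*

*If, in addition, the weights are equal and $\mu$ is Ahlfors regular, then $X\cap B_c$ has strictly smaller packing dimension than $X$, for every $c>0$.*

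No product structure or self-similarity is needed, and $X$ need not contain any rational point. For equal weights, doubling has its usual Euclidean meaning. The corollary then applies to:

- Hausdorff measure on a connected Julia set of a hyperbolic polynomial;
- Hausdorff measure on the limit set of a convex cocompact quasi-Fuchsian group;
- the image of Lebesgue measure under any quasisymmetric embedding $[0,1]\to\mathbb R^n$.

The second assertion extends the dimension drop of [KW], without their explicit rate, from $C^2$ manifolds to all connected Ahlfors regular sets.

For the last result, let $S$ be a finite nonempty set of primes. Take weights $\tau_{i,p}>0$, for $1\le i\le n$ and $p\in S$, with total sum $n+1$. Let $B^S_c$ be the set of $x\in\prod_{p\in S}\mathbb Z_p^n$ for which no nonzero $b\in\mathbb Z^{n+1}$ satisfies
$$|b_0x_{i,p}-b_i|_p<c\|b\|^{-\tau_{i,p}}\qquad\text{for all }i,p.$$
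The badly approximable set of [BDGW, §8] is contained in $\bigcup_{c>0}B^S_c$.

**Theorem 4.** *For each $p\in S$, let $f_p:U_p\to\mathbb Z_p^{n-d}$ be differentiable on an open set $U_p\subset\mathbb Z_p^d$. Assume that $\max_i\tau_{i,p}$ is attained at some $i\le d$ for each $p$, and that*
$$\sum_{p\in S}\min_i\tau_{i,p}>1.\tag{1}$$
*Then $(s_p,f_p(s_p))_{p\in S}\notin\bigcup_{c>0}B_c^S$ for Haar almost every $(s_p)\in\prod_pU_p$.*

Theorem 8.10 of [BDGW] assumes $C^2$ smoothness, stronger conditions on the weights, and bounds on Diophantine exponents of the manifold. Theorem 4 needs no Diophantine hypothesis. It does not cover all the weights allowed in their Theorem 8.13, which also has such a hypothesis.

## 2. Uniform disconnectedness

The idea is that, at every scale, a point of $B_c$ is enclosed by $2n$ rational hyperplanes, and $B_c$ avoids a neighbourhood of each of proportional thickness.

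**Proof of Theorem 2.** By Minkowski's second theorem there is $D=D(n,c)\ge1$ with the following property. Every unimodular lattice $\Lambda$ with $\lambda(\Lambda)\ge c$ has a point within distance $D$ of any given point of $\mathbb R^{n+1}$.

Put $L=3(n+1)D$. Choose $t_0>0$ with $e^{-\tau_nt_0}(L+D)<c$, and set
$$\kappa=ce^{-t_0},\qquad r_0=\frac{\kappa}{n(L+D)}<1.$$

Let $x\in B_c$ and $r=r_0e^{-t}$ with $t\ge0$. Define
$$\Lambda=g_tu(x)\mathbb Z^{n+1},\qquad h(y)=\big(e^{(1+\tau_i)t}(y_i-x_i)\big)_{i=1}^n.$$
Then $g_tu(y)\mathbb Z^{n+1}=u(h(y))\Lambda$.

For each $i\ge1$ and each sign, choose $v\in\Lambda$ within distance $D$ of $L(e_0\pm e_i)$. To each of these $2n$ nonzero vectors attach the affine function
$$\ell_v(y)=v_0+\sum_{j=1}^nv_jh_j(y).$$
Note that $\ell_v(x)=v_0>0$.

Suppose $y\in B_c$. The nonzero vector $g_{t_0}u(h(y))v$ belongs to $g_{t+t_0}u(y)\mathbb Z^{n+1}$, so its norm is at least $c$. Its last $n$ coordinates are smaller than $c$ in absolute value. Its remaining coordinate is $e^{t_0}\ell_v(y)$. Hence
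$$|\ell_v(y)|\ge\kappa\qquad(y\in B_c).\tag{2}$$

If $\rho(y,y')\le r$, then $\|h(y)-h(y')\|\le r_0$, so $|\ell_v(y)-\ell_v(y')|\le\kappa$. By (2), all the functions $\ell_v$ therefore stay positive along any $r$-chain in $B_c$ through $x$.

Now suppose that $h=h(y)$ has $\|h\|\ge2$. Choose $i$ and the sign so that $\pm h_i=-\|h\|$. For the corresponding $v$,
$$\ell_v(y)\le L(1-\|h\|)+D(1+n\|h\|)\le\big(-L/2+(n+1)D\big)\|h\|<0.$$
So every point $y$ of the chain has $\|h(y)\|<2$, which gives $\rho(x,y)\le2e^{-t}=2r/r_0$. Since $x$ may be any point of the chain, we can take $C=2/r_0$. ∎

**Proof of Corollary 3.** Fix $x\in X\cap B_c$ and a small $r>0$. Since $X$ is connected, it contains an $(r/3)$-chain from $x$ to a point at distance greater than $(C+1)r$ from $x$. Stop the chain at the first such point.

If every point of this chain were within $r/3$ of $B_c$, we would obtain an $r$-chain in $B_c$ of diameter greater than $Cr$. This contradicts Theorem 2. Hence there is $y\in X$ with
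$$\rho(x,y)\le(C+2)r,\qquad B_\rho(y,r/3)\cap B_c=\varnothing.\tag{3}$$

By doubling, $B_\rho(y,r/3)$ carries a fixed proportion of the measure of $B_\rho(x,(C+3)r)$. So $x$ is not a $\mu$-density point of $B_c$. The Lebesgue density theorem for doubling measures [He, Chapter 1] gives $\mu(B_c)=0$. (Porosity is used in the same way in [SW].)

Statement (3) says that $X\cap B_c$ is uniformly porous in $X$. A uniformly porous subset of an Ahlfors $s$-regular space has packing dimension less than $s$ [JJKRRS]. For equal weights, $\rho$ is a power of the supremum metric, so the second assertion follows. ∎

## 3. Nullity on manifolds

Write $\phi(r)=r\log(1/r)$.

**Lemma 5.** *Let $E\subset\mathbb R$ be compact, let $F:E\to B_c$, and let $1\le i\le n$. Suppose that for all small $r$,*
$$s,s'\in E,\quad |s-s'|\le r\quad\Longrightarrow\quad\rho(F(s),F(s'))\ll\phi(r)^{1/(1+\tau_i)}.$$
*Then $|F_i(E)|=0$.*

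**Proof.** Cut $E$ at all its bounded complementary intervals of length greater than $r$. Let $N(r)$ be the number of resulting pieces. These intervals have finite total length, so $\int_0^1N(r)\,dr<\infty$. Since $\int_0^{1/2}dr/\phi(r)=\infty$, it follows that
$$\liminf_{r\to0}N(r)\phi(r)=0.$$

Any two points of one piece are joined by a finite sequence in $E$ with steps at most $2r$. By the hypothesis and Theorem 2, the image of the piece under $F$ has $\rho$-diameter $\ll\phi(r)^{1/(1+\tau_i)}$. Its image under $F_i$ therefore has diameter $\ll\phi(r)$. Thus $|F_i(E)|\ll N(r)\phi(r)$ for all small $r$, and the lemma follows. ∎

**Proof of Theorem 1(a) and (b).** First let $F$ be any $C^1$ map from a compact interval to $\mathbb R^n$, and put $E=F^{-1}(B_c)$. If $E'\subset E$ is compact and $|F_i(E')|=0$, then $F_i'=0$ almost everywhere on $E'$. Indeed, $F_i$ is a local diffeomorphism wherever $F_i'\ne0$.

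Since $F$ is Lipschitz, the hypothesis of Lemma 5 holds on $E$ whenever $\tau_i=\tau_1$. For these $i$ we conclude that $F_i'=0$ almost everywhere on $E$.

Now assume that $\beta>1$ and that $F'$ has modulus of continuity $O(r^{\beta-1}\log^\beta(1/r))$. For $i\le k$, consider the compact set
$$E_i=\{s\in E:\ F_j'(s)=0\text{ for all }j<i\}.$$
Let $s,s'\in E_i$ with $|s-s'|\le r$.

- For $j<i$, the mean value theorem gives $|F_j(s)-F_j(s')|\ll\phi(r)^\beta$. Also
$$\frac{\beta}{1+\tau_j}\ge\frac1{1+\tau_k}\ge\frac1{1+\tau_i}.$$
- For $j\ge i$, we have $|F_j(s)-F_j(s')|\ll r$ and $\tau_j\le\tau_i$.

So Lemma 5 applies to $E_i$, and $F_i'=0$ almost everywhere on $E_i$. By induction, $F_1'=\dots=F_k'=0$ almost everywhere on $E$.

Finally, let $F$ be a local parametrisation of $M$. Apply the above on segments parallel to the coordinate axes of $\mathbb R^d$, and use Fubini's theorem. Almost everywhere on $F^{-1}(B_c)$ we get $\nabla F_i=0$ whenever $\tau_i=\tau_1$. This proves (a).

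Under the hypothesis of (b), we get $\nabla F_1=\dots=\nabla F_k=0$ almost everywhere on $F^{-1}(B_c)$. When $\beta=1$, this is already contained in (a). At such a point $\operatorname{rank}DF\le n-k=d-1$, which is impossible for an immersion. Hence $F^{-1}(B_c)$ is null. ∎

## 4. Sharpness: proof of Theorem 1(c)

Write $x=(y,\xi)$, where $\xi=(\xi_2,\dots,\xi_n)$. We choose the base-$R$ digits of $y$ one at a time, so that $(y,\xi)$ is badly approximable for most $\xi$. Each digit will depend only on a coarse approximation to $\xi$, and this gives the regularity. Obstructions visible at that precision are avoided deliberately. The others are avoided with high probability by making random choices.

The use of a second diagonal flow together with quantitative nondivergence comes from Beresnevich, Nesharim and Yang [BNY]. The potential in Step 3 is of the kind familiar from generalised Cantor set constructions.

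Put
$$\sigma_j=\frac{\tau_j}{1+\tau_1},\qquad \sigma=\sum_{j=2}^n\sigma_j=\frac{1-\tau_1}{1+\tau_1},\qquad \alpha_j=\frac{1+\tau_j}{1+\tau_1},\qquad \epsilon=\frac{\sigma_n}{6n}.$$
Let $R$ be a large even integer, and define
$$a=\operatorname{diag}(R^{1/2},R^{-1/2},1,\dots,1),\qquad z=\operatorname{diag}(R^{\sigma/2},R^{\sigma/2},R^{-\sigma_2},\dots,R^{-\sigma_n}).$$
Then $g:=az$ equals $g_T$, where $e^{(1+\tau_1)T}=R$. The matrix $z$ commutes with $u_1(h):=u(h,0,\dots,0)$. In Steps 1–4, implied constants depend only on $n$.

### Step 1. Two measure estimates

**Lemma 6.** *If $l\ge1$, $q\ge nl$ and $\delta>0$, then*
$$\big|\{x\in[0,1)^n:\lambda(z^lg^qu(x)\mathbb Z^{n+1})<\delta\}\big|\ll\delta.$$

**Proof.** We may assume $\delta\le1$. Write $z^lg^q=\operatorname{diag}(d_0,\dots,d_n)$. Since $\sigma/(1-\sigma)=(1-\tau_1)/(2\tau_1)\le n$, we have $d_1=R^{(\sigma l-(1-\sigma)q)/2}\le1$. Also $d_j\le 1$ for $j\ge2$, and $d_0=(d_1\cdots d_n)^{-1}\ge1$.

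A nonzero lattice vector of norm less than $\delta$ therefore yields $b\in\mathbb Z^n\setminus\{0\}$ with $|b_j|<1/d_j$ for all $j$ and $\operatorname{dist}(b\cdot x,\mathbb Z)<\delta/d_0$. There are at most $3^nd_0$ possible $b$. Each accounts for a set of $x$ of measure at most $2\delta/d_0$. ∎

We use the following special case of the Kleinbock–Margulis theorem [KM, Theorem 5.2].

> Let $h\mapsto Q(h)\in\mathrm{SL}_{n+1}(\mathbb R)$, for $h\in\mathbb R$. Suppose that, for every nonzero wedge product $w$ of integer vectors, $Q(h)w$ is affine in $h$ and $\sup_{h\in[0,1]}\|Q(h)w\|\ge c_0>0$. Then $|\{h\in[0,1]:\lambda(Q(h)\mathbb Z^{n+1})<\delta\}|\le C(n,c_0)\,\delta$ for all $\delta>0$.

**Lemma 7.** *Let $l\ge1$, and let $\Lambda$ be a unimodular lattice with $\lambda(z^{4l}\Lambda)\ge R^{-6\epsilon l}$ and $\lambda(z^{6l}\Lambda)\ge R^{-6\epsilon l}$. Then for all $\delta>0$,*
$$\big|\{h\in[0,1]:\lambda(z^lg^{4l}u_1(h)\Lambda)<\delta\}\big|\ll\delta.$$

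**Proof.** We have $z^lg^{4l}u_1(h)=a^{4l}u_1(h)z^{5l}$. Let $w$ be the wedge product of a basis of a nonzero subgroup of $z^{5l}\Lambda$. It suffices to show that $a^{4l}u_1(h)w$ is affine in $h$ and that
$$P:=\sup_{h\in[0,1]}\|a^{4l}u_1(h)w\|\gg1.$$
This is clear in rank $n+1$, so assume the rank is at most $n$.

Write $w=\sum_Jw_Je_J=w^{(0)}+w^{(1)}+w^{(2)}$, where $w^{(i)}$ collects the terms with $\#(J\cap\{0,1\})=i$. Write $w^{(1)}=e_0\wedge v+e_1\wedge v'$, where $v$ and $v'$ involve only $e_2,\dots,e_n$. Then
$$a^{4l}u_1(h)w=w^{(0)}+R^{2l}e_0\wedge(v+hv')+R^{-2l}e_1\wedge v'+w^{(2)}.$$
This is affine in $h$, and it gives
$$\|w^{(0)}\|\le P,\qquad\|w^{(2)}\|\le P,\qquad\|w^{(1)}\|\le2R^{-2l}P.$$

For $J\supset\{0,1\}$ and $J'\cap\{0,1\}=\varnothing$, the Plücker relations give
$$w_Jw_{J'}=\sum_{j\in J'\setminus J}\pm\, w_{(J\setminus\{0\})\cup\{j\}}\;w_{(J'\setminus\{j\})\cup\{0\}}.$$
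Every coordinate on the right belongs to $w^{(1)}$. Hence $\|w^{(0)}\|\,\|w^{(2)}\|\le n\|w^{(1)}\|^2$. (A similar inequality, due to Shah and Yang, is used in [DS].) It follows that at least one of $w^{(0)}$, $w^{(2)}$ has norm $\ll R^{-2l}P$.

The eigenvalue of $z$ on $e_J$ always lies in $[R^{-1},R]$. It is at most $R^{-\sigma_n}$ when $J\cap\{0,1\}=\varnothing$. It is at least $R^{\sigma_n}$ when $J\supset\{0,1\}$, because $J$ omits some index. Therefore:

- if $\|w^{(2)}\|\ll R^{-2l}P$, then $\|z^lw\|\ll R^{-\sigma_nl}P$;
- if $\|w^{(0)}\|\ll R^{-2l}P$, then $\|z^{-l}w\|\ll R^{-\sigma_nl}P$.

The vectors $z^{l}w$ and $z^{-l}w$ represent subgroups of $z^{6l}\Lambda$ and $z^{4l}\Lambda$ respectively. By Minkowski's first theorem, both have norm $\gg R^{-6\epsilon ln}=R^{-\sigma_nl}$. In either case $P\gg1$. ∎

### Step 2. The sets to avoid

Let $\mathcal I_q$ be the partition of $[0,1)$ into half-open intervals of length $R^{-q}$. Let $\ell_{j,N}$ be the largest integer power of $2$ not exceeding $R^{-\alpha_jN}$. Let $\mathcal P_N$ be the partition of $[0,1)^{n-1}$ into half-open boxes with side $\ell_{j,N}$ in the direction $\xi_j$. Both sequences of partitions are nested.

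Call a pair of integers $(q,l)$ *admissible* if $l\ge1$ and $q\ge nl$. For such a pair, let $G_{q,l}$ be the union of the cells of $\mathcal I_q\times\mathcal P_{q+l}$ that contain a point $x$ with
$$\lambda(z^lg^qu(x)\mathbb Z^{n+1})<R^{-\epsilon l}.$$

Conjugating $u(x)$ by $z^lg^q$ multiplies $x_1$ by $R^q$. For $j\ge2$, it multiplies $x_j$ by $R^{\alpha_j(q+l)-l/2}$. So the lattices attached to two points of one cell differ by some $u(h)$ with $\|h\|\le1$. Hence
$$\lambda(z^lg^qu(x)\mathbb Z^{n+1})<(n+1)R^{-\epsilon l}\qquad\text{for all }x\in G_{q,l}.\tag{4}$$
By Lemma 6,
$$|G_{q,l}|\ll R^{-\epsilon l}.\tag{5}$$

For an admissible pair we always write $p=q-4l$. Call the pair

- *initial* if $p<6nl$;
- *short* if $p\ge6nl$ and $l\le\log p$;
- *long* if $p\ge6nl$ and $l>\log p$.

For a short or long pair, $(p,4l)$ and $(p,6l)$ are admissible, and we put
$$G^*_{q,l}=G_{q,l}\setminus(G_{p,4l}\cup G_{p,6l}).$$
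This is a union of cells of $\mathcal I_q\times\mathcal P_{p+6l}$. Let $G^*_{q,l}(\xi)\subset[0,1)$ be its section at $\xi$. We claim that
$$|G^*_{q,l}(\xi)\cap I|\ll R^{-\epsilon l}|I|\qquad\text{for every }\xi\text{ and every }I\in\mathcal I_p.\tag{6}$$

If $I\times\{\xi\}$ meets $G_{p,4l}\cup G_{p,6l}$, it is contained in that union, and the left side of (6) is zero. Otherwise, let $y_0$ be the left endpoint of $I$. Then $\Lambda=g^pu(y_0,\xi)\mathbb Z^{n+1}$ satisfies the hypotheses of Lemma 7, and
$$z^lg^qu(y_0+R^{-p}h,\xi)\mathbb Z^{n+1}=z^lg^{4l}u_1(h)\Lambda.$$
So (6) follows from (4) and Lemma 7.

### Step 3. Avoiding the short pairs

For $I\in\mathcal I_m$ define the finite sum
$$\Phi_\xi(I)=\sum_{\substack{(q,l)\text{ short}\\ p\le m\le q}}4^{q-m}\,\frac{|G^*_{q,l}(\xi)\cap I|}{|I|}.$$
Then $\Phi_\xi([0,1))=0$.

Consider the average of $\Phi_\xi$ over the $R$ children of $I$ in $\mathcal I_{m+1}$. Pairs with $p\le m$ contribute at most $\Phi_\xi(I)/4$. By (6), pairs with $p=m+1$ contribute $\ll\sum_{l\ge1}4^{4l}R^{-\epsilon l}$, so their contribution is at most $1/4$ when $R$ is large. Thus, if $\Phi_\xi(I)<1$, the average is at most $1/2$. In that case at least $R/2$ children $I'$ satisfy $\Phi_\xi(I')<1$.

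Given $\omega\in\{1,\dots,R/2\}^{\mathbb N}$ and $\xi$, define nested intervals as follows. Put $I_0=[0,1)$. Let $I_m$ be the $\omega_m$-th from the left among the children of $I_{m-1}$ with $\Phi_\xi<1$. Let $f_\omega(\xi)$ be the common point of the closures of the $I_m$.

A short pair with $p\le m$ has $p+6l\le m+6\log m$. Consequently, for fixed $\omega$ and $m\ge1$,
$$I_m\text{ depends only on the }\mathcal P_N\text{-cell of }\xi,\quad\text{provided }N\ge m+6\log m.\tag{7}$$

Say that $G_{q,l}$, or $G^*_{q,l}$, is *hit* if it contains $I_q\times\{\xi\}$. If it is not hit, it is disjoint from $I_q\times\{\xi\}$. Since $\Phi_\xi(I_q)<1$, the set $G^*_{q,l}$ is never hit when $(q,l)$ is short.

### Step 4. The remaining pairs are rarely hit

Choose $\xi$ and all the $\omega_m$ independently and uniformly. Given $\xi$ and $\omega_1,\dots,\omega_m$, the interval $I_q$ takes any particular value with probability at most $(2/R)^{q-m}$, for $q\ge m$. Taking $m=0$ with (5), and $m=p$ with (6), we obtain
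$$\mathbb P(G_{q,l}\text{ is hit})\ll2^qR^{-\epsilon l},\qquad \mathbb P(G^*_{q,l}\text{ is hit})\ll2^{4l}R^{-\epsilon l}.$$

An initial pair has $q<(6n+4)l$. For each $l$ there are at most $e^l$ long pairs. So the probability that some initial $G_{q,l}$ or some long $G^*_{q,l}$ is hit is
$$\ll\sum_{l\ge1}\big(2^{(6n+4)l}+(16e)^l\big)R^{-\epsilon l}.$$
Fix $R$ so large that this probability is less than $\eta/2$.

Outside this event, no $G_{q,l}$ is hit. Indeed, take a pair for which $G_{q,l}$ is hit, with $q$ minimal. It is not initial. By minimality, neither $G_{p,4l}$ nor $G_{p,6l}$ is hit. So $G^*_{q,l}$ is hit, which has been excluded for both short and long pairs.

Taking $l=1$ and using the continuity of $\lambda$, we get, outside this event,
$$\lambda\big(zg^qu(f_\omega(\xi),\xi)\mathbb Z^{n+1}\big)\ge R^{-\epsilon}\qquad\text{for all }q\ge n.$$
Since $z$ is a fixed matrix and $g=g_T$, this implies $(f_\omega(\xi),\xi)\in\mathbf{Bad}(\tau)$.

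By Fubini's theorem we can fix $\omega$ and the coordinates $\xi_2,\dots,\xi_{k-1}$ (there are none if $k=2$) so that this conclusion holds on a set $K_0$ of parameters
$$s=(\xi_k,\dots,\xi_n)\in[0,1)^d,\qquad |K_0|>1-\eta/2.$$
Write $f(s)=f_\omega(\xi)$.

### Step 5. Regularity

Implied constants may now depend on all the choices made. Let $\kappa=\eta/(8d)$. For each $j\ge k$ and $N\ge1$, remove from $K_0$ the points with
$$\operatorname{dist}(\xi_j,\ell_{j,N}\mathbb Z)<\kappa N^{-2}\ell_{j,N}.$$
The measure removed is at most $2d\kappa\sum_NN^{-2}<\eta/2$. Let $K\subset(0,1)^d$ be a compact subset of what remains, with $|K|>1-\eta$.

Take distinct $s,s'\in K$ and put $r=\|s-s'\|$. Let $N\ge1$ be least such that the corresponding points $\xi,\xi'$ lie in different cells of $\mathcal P_N$. For $j\ge k$ we have $1/2<\alpha_j\le\alpha_k=1/\beta$. The removal of the strips, and the fact that $\xi,\xi'$ share a cell of $\mathcal P_{N-1}$, give
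$$N^{-2}R^{-N/\beta}\ll r\le R^{-(N-1)/2}.$$
In particular $R^{-N}\ll r^\beta N^{2\beta}$ and $N\ll\log(e/r)$.

Put $m=\lfloor N-1-6\log N\rfloor$. Then $|f(s)-f(s')|\le R^{-m}$. This follows from (7), applied to $\mathcal P_{N-1}$, if $m\ge1$, and is trivial otherwise. Hence
$$|f(s)-f(s')|\ll R^{-N}N^{6\log R}\ll r^\beta\log^A(e/r),\qquad A=2\beta+6\log R.$$

Since $1<\beta<2$, there is a concave modulus of continuity $\psi$ equal to $r^{\beta-1}\log^A(1/r)$ near $0$. We have shown that $|f(s)-f(s')|\ll r\psi(r)$ on $K$. This is Whitney's compatibility condition for the function $f$ with prescribed gradient $0$. By the Whitney extension theorem for a modulus of continuity [St, Chapter VI, §§2 and 4.6], $f$ extends to a $C^1$ function $\tilde f$ on $\mathbb R^d$ whose gradient has modulus of continuity $O(\psi)$.

The graph
$$M=\{(\tilde f(s),\xi_2,\dots,\xi_{k-1},s):s\in(0,1)^d\}$$
is of class $C^\beta_A$, and its points over $K$ lie in $\mathbf{Bad}(\tau)$. This proves (c).

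Finally, this manifold is $C^{1,\alpha}$ for every $\alpha<\beta-1$. Conversely, every $C^{1,\alpha}$ manifold with $\alpha\ge\beta-1$ is of class $C^\beta_\beta$. This gives the last assertion of Theorem 1. ∎

## 5. Proof of Theorem 4

As in [BDGW], we linearise the manifold and apply Minkowski's theorem. The difficulty there is that the resulting denominator $b_0$ may be $p$-adically small. We overcome it by using bad approximability itself and by combining solutions attached to different primes.

Write $\tau_p^+=\max_i\tau_{i,p}$ and $\tau_p^-=\min_i\tau_{i,p}$. Choose $i(p)\le d$ with $\tau_{i(p),p}=\tau_p^+$. At each prime $p$, fix all parameters except the $i(p)$-th. This gives differentiable curves $\gamma_p=(\gamma_{i,p})_i$, defined on open subsets of $\mathbb Z_p$, with $\gamma_{i(p),p}(s)=s$. By Fubini's theorem, it suffices to show that
$$E=\{(s_p)_p:\ (\gamma_p(s_p))_p\in B_c^S\}$$
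is null for each $c\in(0,1]$.

Haar measure on $\prod_p\mathbb Z_p$ is doubling for the ultrametric $\max_p|s_p-s_p'|_p^{1/\tau_p^+}$. By the density theorem, it suffices to prove the following claim.

> For each $s\in E$ and all large $H$, some ball of radius $\gg1/H$, at distance $\ll1/H$ from $s$, is disjoint from $E$.

The constants may depend on $s$, but not on $H$.

**Linearisation.** Fix $s\in E$. Put $x_{i,p}=\gamma_{i,p}(s_p)$ and $v_{i,p}=\gamma_{i,p}'(s_p)$. Define linear forms
$$L_{i,p}(b)=b_0x_{i,p}-b_i,\qquad L_p=L_{i(p),p},\qquad M_{i,p}=L_{i,p}-v_{i,p}L_p.$$
Note that $M_{i(p),p}=0$. Put $V=\max_{i,p}|v_{i,p}|_p\ge1$, $c'=c/(2V)$ and $P=\prod_{p\in S}p$.

For $\nu\in S$ and $K\ge1$, consider the conditions
$$|M_{i,p}(b)|_p\le c'H^{-\tau_{i,p}}\quad(\text{all }i,p),$$
$$|L_p(b)|_p\le c'H^{-\tau_p^+}\quad(p\ne\nu),\qquad |L_\nu(b)|_\nu\le KH^{-\tau_\nu^+}.$$
When $H$ is large in terms of $K$, they define a subgroup of $\mathbb Z^{n+1}$ of index $\ll H^{n+1}/K$, with a constant independent of $K$. Fix $K$ large enough. By Minkowski's theorem, for each $\nu$ and all large $H$ there is a nonzero solution $b^\nu$ with $\|b^\nu\|\le H/(P\cdot\#S)$. It satisfies
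$$|L_{i,p}(b^\nu)|_p\le VKH^{-\tau_{i,p}}\qquad\text{for all }i,p.\tag{8}$$

**Each denominator is large at some prime.** Choose an integer $N=\prod_{p\in S}p^{k_p}$, independent of $H$, such that
$$VKp^{k_p}<cN^{\tau_p^-}\qquad\text{for all }p\in S.$$
By (1), this holds if $p^{k_p}\asymp Y^{\tau_p^-}$ with $Y$ sufficiently large.

Suppose $N$ divides $b_0^\nu$. For large $H$, (8) then forces $N$ to divide every coordinate of $b^\nu$. The nonzero integer vector $b'=b^\nu/N$ satisfies
$$|L_{i,p}(b')|_p\le VKp^{k_p}H^{-\tau_{i,p}}<c(H/N)^{-\tau_{i,p}}\le c\|b'\|^{-\tau_{i,p}}$$
for all $i,p$. This contradicts $s\in E$. Hence for each $\nu\in S$ there is $\pi(\nu)\in S$ with $|b_0^\nu|_{\pi(\nu)}\ge1/N$.

**Combining the solutions.** Let $T\subset S$ be a cycle of the map $\pi$, so that $\pi(T)=T$. For $p\in T$, choose $\nu(p)\in T$ maximising $|b_0^{\nu}|_p$ over $\nu\in T$. This maximum is at least $1/N$. Put
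$$b=\sum_{p\in T}\frac Pp\,b^{\nu(p)}.$$
For $p\in T$, the term indexed by $p$ in the sum for $b_0$ is $p$-adically strictly larger than all the others. So $|b_0|_p\ge1/N$ for every $p\in T$. Moreover $0<\|b\|\le H$, and
$$|M_{i,p}(b)|_p\le c'H^{-\tau_{i,p}},\qquad |L_p(b)|_p\le\begin{cases}KH^{-\tau_p^+},&p\in T,\\ c'H^{-\tau_p^+},&p\notin T.\end{cases}$$

**The ball.** Put $h_p^*=-L_p(b)/b_0$ for $p\in T$, and $h_p^*=0$ otherwise. Then $|h_p^*|_p\le NKH^{-\tau_p^+}$.

Suppose $|h_p-h_p^*|_p\le c'H^{-\tau_p^+}$ for all $p$. Then $|L_p(b)+b_0h_p|_p\le c'H^{-\tau_p^+}$. By differentiability at $s_p$,
$$b_0\gamma_{i,p}(s_p+h_p)-b_i=M_{i,p}(b)+v_{i,p}\big(L_p(b)+b_0h_p\big)+\text{error},$$
where the error has $p$-adic absolute value $o(H^{-\tau_p^+})$, uniformly in such $h$. For large $H$, the whole expression therefore has absolute value at most
$$\tfrac c2H^{-\tau_{i,p}}<c\|b\|^{-\tau_{i,p}}.$$
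So $s+h\notin E$. This proves the claim, and with it Theorem 4. ∎
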